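\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\nextpart}[1]{\medskip\noindent\textbf{(#1).}}
\newenvironment{claim}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\title{Adjoints as Brian\c con-Skoda coefficients in regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13H05, 13B22, 14F18}

\begin{document}
\maketitle

\section*{Introduction}

Let $I$ be an ideal generated by $\ell$ elements in a regular noetherian domain $R$. The Brian\c con-Skoda theorem of \cite{LS} places the integral closure of $I^{n+\ell-1}$ inside $I^n$. In \cite{L}, Lipman replaced the integral closure $\bar I$ by a larger ideal, the \emph{adjoint} $\tl I$, and proved (Theorem (1.4.1) there) that
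\[
\tl{I^{n+\ell-1}}\subset I^n\quad(n\gg0),\qquad\qquad \tl{I^{n+\ell}}\subset I^n\quad(n\ge0).
\]
He obtained the first inclusion for all $n\ge1$ when $\operatorname{gr}_IR$ has a homogeneous regular element of positive degree. He also conjectured a formula with coefficients: for $R$ local and $\ell$ the analytic spread of $I$, his Conjecture (1.6) amounts to
\begin{equation}
\tl{I^{n+\ell-1}}=I^n\,\tl{I^{\ell-1}}\qquad(n\ge1).\tag{$*$}
\end{equation}

We study how much of this coefficient survives in arbitrary characteristic. The main result, Theorem (1.5), gives for every $\ell\ge2$
\begin{equation}
\tl{I^{n+\ell-1}}\subset I^n\,\tl I\qquad(n\ge1).\tag{$**$}
\end{equation}
Nothing is assumed about the characteristic, excellence, or resolution of singularities. So the restrictions in Lipman's theorem disappear, and a coefficient is gained. In particular, $(*)$ holds for ideals of analytic spread two in every regular local ring. The theorem also yields, for adjoints, the first nontrivial case of the coefficient theorem of Aberbach and Huneke \cite{AH}, which Lipman had derived from $(*)$.

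The known route to $(*)$ is through the vanishing of $H^i(Y,I\omega_Y)$, $i>0$, on a resolution $Y$. That vanishing holds in dimension two and in characteristic zero (\cite{L} and its appendix by Cutkosky; see also \cite{Mu}). It also holds in certain three-dimensional cases \cite{Aj}, \cite{Is}, and for sequences of point blowups \cite{IY}. But Ishizuka and Yoshikawa have shown that it fails in dimension four in every characteristic $p>0$ \cite[Example 5.1]{IY}. Skoda theorems for test ideals \cite{HY} concern ideals \emph{smaller} than adjoints, and so do not give inclusions like $(**)$.

Our starting point is the recent proof of the Brian\c con-Skoda theorem by Ma, McDonald, R.G., and Schwede \cite{MMRS}, which uses no vanishing. The construction in (1.3) below is theirs, and $(**)$ without the coefficient is a short step from it. The new point is that this construction attaches to each $s\in\tl{I^{n+\ell-1}}$ an expression $s=\sum a_\alpha f^\alpha$ in the generators $f_i$ of $I$ whose coefficients are \emph{canonical modulo $I$}, and that these coefficients behave well under quadratic transformations. They can therefore be examined one valuation at a time.

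Section 2 asks whether the coefficient $\tl I$ in $(**)$ can be replaced by $\tl{I^{c}}$ with $c$ close to $\ell$. It cannot. In characteristic $p$, the inclusion fails, even modulo $I^{n+1}$, as soon as
\[
c>1+\frac{p^2+1}{p^2+p}\,(\ell-2).
\]
Thus the exponent in $(**)$ is optimal for $\ell=3$, and no weakening of $(*)$ with a bounded loss in the exponent is true: the loss grows linearly with $\ell$. For $\ell\ge4$ we have not determined the best exponent.

Section 3 treats ideals primary for the maximal ideal. These behave better: for them $(*)$ does hold modulo $I^{n+1}$, in every regular local ring.

\section*{1. Adjoints and canonical coefficients}

\nextpart{1.1}
Throughout, $R$ is a regular noetherian domain with fraction field $K$, and $I$ is a nonzero $R$-ideal. A \emph{prime divisor} of $R$ is a valuation $v$ of $K$, with value group $\mathbb Z$, whose ring $R_v$ contains $R$ and is essentially of finite type over $R$. Put $\delta_R(v):=v(J_{R_v/R})$, where $J_{S/R}$ denotes the $0$-th Fitting ideal of $\Omega^1_{S/R}$. The adjoint of $I$ is \cite[(1.1), (1.2)]{L}
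\[
\tl I:=\{\,r\in R\mid v(r)+\delta_R(v)\ge v(I)\text{ for all prime divisors }v\text{ with }v(I)>0\,\}.
\]
It contains $\bar I$ and depends only on $\bar I$. For any ideal $J$ we have $\bar J\,\tl I\subset\tl{JI}$. When $R$ is local, $\ell(I)$ denotes the analytic spread of $I$.

If $R'\subset K$ is regular and essentially of finite type over $R$, then every prime divisor $v$ of $R'$ is one of $R$, and by \cite[(1.1)]{LS},
\begin{equation}
\delta_R(v)=\delta_{R'}(v)+v(J_{R'/R}).\tag{1.1.1}
\end{equation}
We use two cases. If $R'$ is a localization of $R$, then $J_{R'/R}=R'$, so $\tl I\subset\tl{IR'}$. If $(R,\fm)$ is local of dimension $d\ge2$ and $R'$ is a \emph{quadratic transform} of $R$, i.e., a local ring on the blowup of $\fm$, then $\fm R'=eR'$ for some $e$, and $J_{R'/R}=e^{d-1}R'$. In this case $e^{d-1}\tl I\subset\tl{IR'}$.

\nextpart{1.2}
By a \emph{model} of $R$ we mean a normal integral scheme $Y$ with a projective birational map $\pi\colon Y\to\Spec R$. Normalized blowups are models (the normalization is finite, by \cite[Thm.~2]{LS}), and any two models are dominated by a third. Put $\cD_Y:=\pi^!R$, and let $\Tr_Y\colon\RG(Y,\cD_Y)\to R$ be the trace map of Grothendieck duality. We need the following standard facts.

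(a) The complex $\cD_Y$ has no cohomology in negative degrees. The trace identifies its generic stalk with $K$. This identifies $\mathcal H^0(\cD_Y)$ with the reflexive subsheaf $\omega_Y$ of $K$ whose stalk at a codimension-one point, with valuation $v$, is $\{r\mid v(r)\ge-\delta_R(v)\}$. (See \cite[(2.3)]{LS}, \cite[(1.3)]{L}.) Hence if $\cL:=I\cO_Y$ is invertible,
\[
\tl{I^m}\subset H^0(Y,\cL^m\omega_Y)=H^0(Y,\cL^m\otimes\cD_Y)\qquad(m\ge0).
\]

(b) For a map of models $g\colon Y'\to Y$ we have $\cD_{Y'}=g^!\cD_Y$. There is a trace $\Tr_g\colon\mathbf Rg_*\cD_{Y'}\to\cD_Y$, which is the identity at the generic point, and $\Tr_{Y'}=\Tr_Y\circ\Tr_g$. The functor $g^!$ and its trace commute with flat base change. (See \cite[Chap.~4]{L3}.)

(c) Let $(R,\fm)$ be local of dimension $d\ge2$, and let $X$ be the blowup of $\fm$. Then $X$ is regular and $\cD_X=\omega_X=(\fm\cO_X)^{1-d}$. \emph{The map $R\to\RG(X,\omega_X)$ given by the section $1$ is an isomorphism, inverse to $\Tr_X$.} Indeed, $\RG(X,\cO_X)=R$, and $\omega_X/\cO_X$ is filtered by the sheaves $\cO_{\mathbb P^{d-1}}(-j)$, $0<j<d$, which have no cohomology.

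\nextpart{1.3}
Fix generators $f_1,\dots,f_\ell$ of $I$. Let $n\ge1$, and put $m:=n+\ell-1$. The following construction is that of \cite[\S2]{MMRS}.

Let $P:=\mathbb Z[T_1,\dots,T_\ell]$ and $\fn:=(T_1,\dots,T_\ell)P$. By \cite[\S3]{BE}, the ideal $\fn^n$ has a graded free resolution
\[
G^{(n)}\colon\qquad0\to G_{\ell-1}\to\dots\to G_1\to G_0,\qquad G_j=P(-n-j)^{\beta_j},
\]
in which $G_0$ has a basis $(e_\alpha)_{|\alpha|=n}$ with $e_\alpha\mapsto T^\alpha$. Substituting $f_i$ for $T_i$ gives a complex $C=C^{(n)}:=G^{(n)}\otimes_PR$ of finite free $R$-modules. Its differentials have entries in $I$. So there are two maps of complexes, with targets in degree $0$:
\[
\epsilon\colon C\to R,\quad e_\alpha\mapsto f^\alpha;\qquad\qquad
\gamma\colon C\to(R/I)[T],\quad e_\alpha\mapsto T^\alpha.
\]

Let $Y$ be a model on which $\cL=I\cO_Y$ is invertible. The $f_i$ define a map $Y\to\mathbb P^{\ell-1}_{\mathbb Z}$ under which $\cO(1)$ pulls back to $\cL$. Sheafify the resolution $G^{(n)}\to\fn^n$, twist by $m$, and pull back. We obtain a locally split exact sequence
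\[
0\to\cO_Y^{\beta_{\ell-1}}\to\cL^{\oplus\beta_{\ell-2}}\to\dots\to(\cL^{\ell-1})^{\oplus\beta_0}\to\cL^m\to0.
\]
In other words, the subcomplex $\cG_Y$ of $C\otimes\cO_Y$ with terms $C_j\otimes\cL^{\ell-1-j}$ is a resolution of $\cL^m$, via $\epsilon$. The maps $\cL^m\leftarrow\cG_Y\to C\otimes\cO_Y$ define a derived-category map
\[
\theta_Y\colon\cL^m\to C\otimes\cO_Y.
\]
The composite $(\epsilon\otimes1)\theta_Y$ is the inclusion $\cL^m\hookrightarrow\cO_Y$. For any map of models $g\colon Y'\to Y$ we have $\theta_{Y'}=\mathbf Lg^*\theta_Y$.

\nextpart{1.4}
By (1.2)(a), any $s\in\tl{I^m}$ is an element of $H^0(Y,\cL^m\otimes\cD_Y)$. Put
\begin{align*}
\lambda_Y(s)&:=(\theta_Y\otimes1)(s)\in H^0(Y,C\otimes\cD_Y)=H^0\bigl(C\otimes_R\RG(Y,\cD_Y)\bigr),\\
\kappa_R(s)&:=(1\otimes\Tr_Y)\lambda_Y(s)\in H_0(C),\\
\gamma_R(s)&:=\gamma\,\kappa_R(s)\in(R/I)[T].
\end{align*}
These are $R$-linear in $s$, and $\gamma_R(s)$ is a form of degree $n$.

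\begin{claim}{Lemma (1.4.1)}
{\rm(i)} $\kappa_R(s)$ is independent of $Y$, and commutes with localization of $R$.

{\rm(ii)} $\epsilon\,\kappa_R(s)=s$.

{\rm(iii)} $\gamma_R(f_is)=T_i\,\gamma_R(s)$, where the left side is formed with $n+1$ in place of $n$.

{\rm(iv)} If $R$ is a discrete valuation ring and $\ell\ge2$, then $\gamma_R(s)=0$.
\end{claim}

\begin{proof}
(i) Let $g\colon Y'\to Y$ be a map of models. Since $\theta_{Y'}=\mathbf Lg^*\theta_Y$, the projection formula shows that $\Tr_g\lambda_{Y'}(s)=(\theta_Y\otimes1)(\Tr_gs)$. Now $\Tr_gs=s$, because $\cL^m\omega_Y$ is torsion-free and the equality holds at the generic point. So $\Tr_g\lambda_{Y'}(s)=\lambda_Y(s)$, and both assertions follow from (1.2)(b).

(ii) Since $(\epsilon\otimes1)\theta_Y$ is the inclusion, $\epsilon\,\kappa_R(s)=\Tr_Y(s)=s$.

(iii) Multiplication by $T_i$ lifts to a degree-preserving map $G^{(n)}(-1)\to G^{(n+1)}$. The $j$-th terms of both complexes are generated in degree $n+1+j$, so the lift is given by integer matrices. On $G_0$ it sends the basis element corresponding to $T^\alpha$ to the one corresponding to $T_iT^\alpha$. The same matrices define a map $C^{(n)}\to C^{(n+1)}$. This map carries the first complex $\cG_Y$ into the second, and covers $f_i\colon\cL^m\to\cL^{m+1}$. It therefore takes $\kappa_R(s)$ to $\kappa_R(f_is)$. Now apply $\gamma$.

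(iv) Here $Y=\Spec R$ and $\cD_Y=R$. So $\kappa_R(s)$ is represented by an element of the $0$-th term of $\cG_Y$, which is $I^{\ell-1}C_0\subset IC_0$.
\end{proof}

Traces go from a model down to $R$. The next result lets us go the other way.\footnote{If $R$ is excellent and there is a regular model $Y$ with $I\cO_Y$ invertible, one could instead use the theorem of \cite{CR} that $\Tr_Y$ is an isomorphism. We need that only for the blowup of a point, where it is elementary.}

\begin{claim}{Proposition (1.4.2)}
Let $(R,\fm)$ be local of dimension $d\ge2$, and let $R'$ be a quadratic transform of $R$, with $\fm R'=eR'$. Then for all $s\in\tl{I^m}$,
\[
\kappa_{R'}(e^{d-1}s)=e^{d-1}\kappa_R(s)\qquad\text{in }H_0(C\otimes_RR').
\]
\end{claim}

\begin{proof}
The left side is defined, by (1.1). Let $X$ be the blowup of $\fm$, so that $R'=\cO_{X,x}$ for some $x$. Let $Y$ be the normalized blowup of $\fm I$, and let $g\colon Y\to X$ be the natural map. Put
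\[
\zeta:=\Tr_g\lambda_Y(s)\in H^0(X,C\otimes\omega_X).
\]
Then $\Tr_X\zeta=\kappa_R(s)$. By (1.2)(c), it follows that $\zeta$ is the image of $\kappa_R(s)$ under the map induced by the section $1$ of $\omega_X$. So the germ $\zeta_x$ is the image of $\kappa_R(s)$ under the natural map
\[
H_0(C)\to H_0(C\otimes e^{1-d}R').
\]

On the other hand, $Y':=Y\times_X\Spec R'$ is a model of $R'$. Let $g'\colon Y'\to\Spec R'$ be its structure map. By flat base change, the restriction of $\cD_Y=g^!\omega_X$ to $Y'$ is $g'^{\,!}(e^{1-d}R')$. The isomorphism $e^{1-d}R'\to R'$ given by multiplication by $e^{d-1}$ identifies this complex with $g'^{\,!}R'$, compatibly with traces. Generically the identification is multiplication by $e^{d-1}$, so it takes the section $s$ to $e^{d-1}s$. As $\theta_Y$ restricts to $\theta_{Y'}$, the same isomorphism takes $\zeta_x$ to $\kappa_{R'}(e^{d-1}s)$. Comparing the two descriptions of $\zeta_x$ gives the result.
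\end{proof}

\nextpart{1.5}
For an integer $\ell$, put
\[
I_{<\ell}:=\{\,r\in R\mid r\in IR_\fp\text{ for every prime }\fp\supset I\text{ with }\ell(IR_\fp)<\ell\,\}.
\]

\begin{claim}{Theorem (1.5)}
Let $I$ be an ideal generated by $\ell\ge2$ elements in a regular noetherian domain $R$. Then for all $n\ge1$,
\[
\tl{I^{n+\ell-1}}\subset I^n\bigl(\tl I\cap I_{<\ell}\bigr).
\]
\end{claim}

\begin{proof}
Let $s\in\tl{I^{n+\ell-1}}$, and let $\sum a_\alpha e_\alpha\in C_0$ represent $\kappa_R(s)$. Then $s=\sum a_\alpha f^\alpha$ by (1.4.1)(ii), and $\gamma_R(s)$ is the residue of $\sum a_\alpha T^\alpha$ modulo $I$. We show that every $a_\alpha$ lies in $\tl I$ and in $I_{<\ell}$.

Let $v$ be a prime divisor of $R$, and let $R_0$ be the localization of $R$ at the center of $v$. Suppose $R_i$ has been defined and $d_i:=\dim R_i\ge2$. Let $R_{i+1}$ be the quadratic transform of $R_i$ dominated by $R_v$, and let $e_i$ generate the extension to $R_{i+1}$ of the maximal ideal of $R_i$. By (1.1.1),
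\[
\delta_{R_{i+1}}(v)=\delta_{R_i}(v)-(d_i-1)\,v(e_i)<\delta_{R_i}(v).
\]
Hence the sequence stops. Its last term is a discrete valuation ring dominated by $R_v$, so it equals $R_v$. The element $\Delta:=\prod_ie_i^{d_i-1}$ thus has value $\delta_R(v)$. Applying (1.4.1)(i), then (1.4.2) repeatedly, and finally (1.4.1)(iv), we get
\[
\Delta\,\gamma_R(s)=\gamma_{R_v}(\Delta s)=0\qquad\text{in }(R_v/IR_v)[T].
\]
This says that $v(a_\alpha)+\delta_R(v)\ge v(I)$ for all $\alpha$. As $v$ was arbitrary, $a_\alpha\in\tl I$.

Now let $\fp\supset I$ be a prime with $\ell(IR_\fp)<\ell$. Then $f_1,\dots,f_\ell$ are analytically dependent in $R_\fp$. That is, there is a form $\Phi\in R_\fp[T]$ having a unit coefficient, with $\Phi(f)=0$. By (1.4.1)(i) and (iii),
\[
\Phi\cdot\gamma_R(s)=\gamma_{R_\fp}\bigl(\Phi(f)s\bigr)=0\qquad\text{in }(R_\fp/IR_\fp)[T].
\]
A polynomial with a unit coefficient is not a zero-divisor (McCoy's theorem). So every $a_\alpha$ lies in $IR_\fp$.
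\end{proof}

\nextpart{1.6}
For the rest of this section $(R,\fm)$ is local. To pass from generators to analytic spread we use the faithfully flat extension $S:=R[t]_{\fm R[t]}$, which has infinite residue field.

\begin{claim}{Lemma (1.6.1)}
For every nonzero $R$-ideal $J$, we have $\tl{JS}=\tl J\,S$.
\end{claim}

\begin{proof}
The inclusion $\tl JS\subset\tl{JS}$ follows from \cite[Lemma (1.4.2)]{L} and localization. Conversely, let $v$ be a prime divisor of $R$. Extend it to $K(t)$ by giving each polynomial the least value of its coefficients. The extension $w$ is a prime divisor of $S$, with $w(JS)=v(J)$. Since $R_w$ is a localization of $R_v[t]$, we have $\delta_S(w)=\delta_R(v)$. Hence every polynomial in $\tl{JS}$ has its coefficients in $\tl J$.
\end{proof}

\begin{claim}{Corollary (1.6.2)}
For $R$ local, the conclusion of Theorem {\rm(1.5)} holds whenever $\ell\ge\max(2,\ell(I))$.
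\end{claim}

\begin{proof}
Let $I_0$ be a reduction of $IS$ generated by $\ell$ elements. Then
\[
\tl{I^{n+\ell-1}}S=\tl{I_0^{n+\ell-1}}\subset I^n\bigl(\tl IS\cap(I_0)_{<\ell}\bigr).
\]
Consider a polynomial in $\tl IS\cap(I_0)_{<\ell}$. By McCoy's theorem, its coefficients lie in $\tl I$. If $\fp\supset I$ and $\ell(IR_\fp)<\ell$, then $\ell(I_0S_{\fp S})=\ell(IR_\fp)<\ell$. So the polynomial lies in $IS_{\fp S}$, and its coefficients lie in $IR_\fp$. Thus $\tl IS\cap(I_0)_{<\ell}\subset(\tl I\cap I_{<\ell})S$. Now contract to $R$.
\end{proof}

\begin{claim}{Corollary (1.6.3)}
Lipman's conjecture $(*)$ holds for every ideal of analytic spread at most two in a regular local ring. For such an ideal,
\[
\tl{I^{n+1}}=I\,\tl{I^n}=I^n\,\tl I\qquad(n\ge1).
\]
\end{claim}

\begin{proof}
By (1.6.2), $\tl{I^{n+1}}\subset I^n\tl I\subset I\,\tl{I^n}\subset\tl{I^{n+1}}$. This is $(*)$ when $\ell(I)=2$. If $\ell(I)=1$, then $I$ is principal, and $(*)$ is clear.
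\end{proof}

Let $h$ be the largest height of a minimal prime of $I$, and let $I^{\rm un}$ be the intersection of the isolated primary components of $I$. With $\ell=\ell(I)$, Aberbach and Huneke proved for equicharacteristic $R$ that $\overline{I^{n+\ell-1}}\subset I^n(I^{\ell-h})^{\rm un}$ \cite[Thm.~3.3]{AH}. Lipman showed in \cite[(1.6.2)]{L} that $(*)$ would give the same inclusion for adjoints. When $\ell=h$, that inclusion is contained in our (1.6.2). The next result proves it when $\ell=h+1$.

\begin{claim}{Corollary (1.6.4)}
If $\ell=\ell(I)>h$, then $\tl{I^{n+\ell-1}}\subset I^n\bigl(\tl I\cap I^{\rm un}\bigr)$ for all $n\ge1$.
\end{claim}

\begin{proof}
For each minimal prime $\fp$ of $I$ we have $\ell(IR_\fp)\le h<\ell$. So $I_{<\ell}\subset I^{\rm un}$, and (1.6.2) applies.
\end{proof}

\section*{2. A bound on the exponent}

Over a discrete valuation ring, $\kappa_R(s)$ has a representative with coefficients in $I^{\ell-1}$. The proof of (1.5) retains only that they lie in $I$, because the representative is ambiguous modulo $I$. One might hope that a finer argument would recover almost all of the exponent $\ell-1$. We show that this is not so.

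\begin{claim}{Theorem (2.1)}
Let $p$ be a prime, let $\ell\ge3$, and let $c$ be an integer with
\[
c>1+\frac{p^2+1}{p^2+p}\,(\ell-2).
\]
Then there is a regular local ring $R$, essentially of finite type over $\mathbb F_p$, and an $R$-ideal $I$ generated by $\ell$ elements and of analytic spread $\ell$, such that
\[
\tl{I^{n+\ell-1}}\not\subset I^n\,\tl{I^c}+I^{n+1}\qquad\text{for every }n\ge1.
\]
\end{claim}

The example is built from an inseparable equation, of the kind familiar from Raynaud's counterexample to Kodaira vanishing \cite{Ra}. In the family of plane curves $w^p+x(x^M-z^p)^p=0$, with $M\equiv1\pmod p$, the singularity $w^p+x^{Mp+1}$ at $z=0$ splits into $M$ cusps of type $(p,p+1)$. These cusps impose a condition on adjoints that the special curve does not. We take $\ell-2$ copies of a higher-dimensional version, all depending on the same parameter $z$, so that their effects add up.

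\nextpart{2.2}
Put $N:=\ell-2$. Note that
\[
\frac1p+\frac{p-1}{p+1}=\frac{p^2+1}{p^2+p}.
\]
So we can choose integers $\rho\ge1$ and $M>1$, with $M\equiv1\pmod p$, such that for $r:=Mp+1$,
\begin{equation}
c\ \ge\ 1+\frac1\rho+N\Bigl(\frac1p+\frac1r+\frac{p-1}{p+1}\Bigr).\tag{2.2.1}
\end{equation}
Put $k:=2\rho\ell$. Let $R$ be the localization at the origin of the polynomial ring over $\mathbb F_p$ in the $d:=2+N(p+1)$ variables
\[
z,\quad u,\quad w_i,\quad y_i,\quad x_{ij}\qquad(1\le i\le N,\ 1\le j\le p-1).
\]
Define
\begin{gather*}
g_{ij}:=x_{ij}^M-z^p,\qquad B_i:=w_i^p+y_i^r+\sum_jx_{ij}^r,\\
b_i:=w_i^p+y_i^r+\sum_jx_{ij}g_{ij}^p=B_i-z^{p^2}\sum_jx_{ij},
\end{gather*}
and
\[
I:=(b_1,\dots,b_N,\ zu^\rho,\ u^k),\qquad a:=\prod_{i,j}x_{ij}^{M-1},\qquad s_n:=a\,u^{\rho+kn}.
\]
We will show that $s_n$ lies in $\tl{I^{n+\ell-1}}$ but not in $I^n\tl{I^c}+I^{n+1}$. Write $\delta$ for $\delta_R$.

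\begin{claim}{Lemma (2.2.2)}
For every prime divisor $v$ of $R$,
\[
v(a)+\delta(v)+1\ \ge\ v(z)+v(u)+\sum_iv(B_i).
\]
\end{claim}

\begin{proof}
We first recall a standard inequality. Let $\varphi_1,\dots,\varphi_d$ be nonzero elements of $R$, and let $\Delta$ be their Jacobian determinant with respect to the variables. Then
\begin{equation}
v(\Delta)+\delta(v)+1\ \ge\ \sum_tv(\varphi_t).\tag{2.2.3}
\end{equation}
Indeed, $R_v$ is essentially smooth over $\mathbb F_p$, so $\Omega^1_{R_v/\mathbb F_p}$ is free of rank $d$. The exterior product of the differentials of the variables is a generator of $\Omega^d_{R_v/\mathbb F_p}$ times an element of value $\delta(v)$. If $\varpi$ is a uniformizer of $R_v$, then each $d\varphi_t/\varphi_t$ is an integer multiple of $d\varpi/\varpi$ plus a regular form. So the product of these $d$ forms has at most a simple pole, which is (2.2.3).

Let $\nu_i$ be the least value of the monomials of $B_i$. If $v(B_i)>\nu_i$, then this least value is attained at least twice. Hence $r\,v(\xi_i)=\nu_i$ for some $\xi_i$ among $y_i$ and the $x_{ij}$. In the list of all the variables, replace $\xi_i$ by $B_i$ for each such $i$. Since $r\equiv1\pmod p$, the resulting list has Jacobian $\prod\xi_i^{r-1}$. So (2.2.3) gives
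\[
\delta(v)+1\ \ge\ v(z)+v(u)+\sum_i\Bigl(v\bigl(w_iy_i\textstyle\prod_jx_{ij}\bigr)+v(B_i)-\nu_i\Bigr).
\]
Add $v(a)$ to both sides, and observe that
\[
v\bigl(w_iy_i\textstyle\prod_jx_{ij}^M\bigr)\ \ge\ \Bigl(\dfrac1p+\dfrac{1+(p-1)M}{r}\Bigr)\nu_i
=\Bigl(1+\dfrac1p-\dfrac Mr\Bigr)\nu_i\ \ge\ \nu_i.\qedhere
\]
\end{proof}

\begin{claim}{Lemma (2.2.4)}
For every $n\ge1$, $s_n\in\tl{I^{n+\ell-1}}$.
\end{claim}

\begin{proof}
Let $v$ be a prime divisor with $\mu:=v(I)>0$. Then $v(u)\ge1$, since $u^k\in I$.

If $2\rho\,v(u)\ge\mu$, then $v(s_n)\ge kn\,v(u)\ge\ell n\mu\ge(n+\ell-1)\mu$.

If $2\rho\,v(u)<\mu$, then $v(z)>\mu/2$, because $zu^\rho\in I$. Hence $v(z^{p^2})>\mu$, and so $v(B_i)\ge\mu$ for all $i$. By (2.2.2),
\[
v(s_n)+\delta(v)+1\ \ge\ \sum_iv(B_i)+v(zu^\rho)+n\,v(u^k)+v(u)\ \ge\ (N+1+n)\mu+1.
\]
In both cases $v(s_n)+\delta(v)\ge(n+\ell-1)\mu$.
\end{proof}

\begin{claim}{Lemma (2.2.5)}
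The ideal $\tl{I^c}+I$ is contained in the monomial ideal
\[
\fa:=(z,\ u^{\rho+1},\ w_i,\ y_i,\ x_{ij}^M)_{i,j}.
\]
\end{claim}

\begin{proof}
Clearly $I\subset\fa$. Put $\fq:=(u^{\rho+1},w_i,y_i,g_{ij})_{i,j}$, so that $\fq+zR=\fa$. The $d-1$ generators of $\fq$, together with $z$, form a regular sequence. Hence every associated prime $\fp$ of $\fq$ has height $d-1$ and does not contain $z$. It suffices to show that $\tl{I^c}\subset\fq R_\fp$ for each such $\fp$.

In $R_\fp$ the element $z$ is a unit, and hence so are the $x_{ij}$ and the derivatives $\partial g_{ij}/\partial x_{ij}=x_{ij}^{M-1}$. Therefore $u$ and the $w_i,y_i,g_{ij}$ form a regular system of parameters of $R_\fp$. Put
\[
\tau_{ij}:=z\,x_{ij}^{-(M-1)/p},\qquad w_i':=w_i+\sum_j\tau_{ij}g_{ij}.
\]
Replacing each $w_i$ by $w_i'$ gives another regular system of parameters, and does not change $\fq R_\fp$. Since $\tau_{ij}^p=x_{ij}-x_{ij}^{1-M}g_{ij}$, we have
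\[
b_i=w_i'^{\,p}+y_i^r+\sum_jx_{ij}^{1-M}g_{ij}^{p+1}.
\]

Let $D$ be the least common multiple of $\rho$, $p$, $r$ and $p+1$. Let $v$ be the monomial valuation of $R_\fp$, in the new parameters, with
\[
v(u)=D/\rho,\qquad v(w_i')=D/p,\qquad v(y_i)=D/r,\qquad v(g_{ij})=D/(p+1).
\]
Then $v(I)\ge D$. The weights are coprime integers, so $v$ is a prime divisor and $\delta(v)+1$ is the sum of the values of the parameters (see e.g.\ \cite{HS}). By (2.2.1), this sum is at most $(c-1)D$. Hence every $q\in\tl{I^c}$ satisfies
\[
v(q)\ge cD-\delta(v)>D=v(u^\rho).
\]
So $q$ is an $R_\fp$-linear combination of monomials in the parameters, each of value greater than $v(u^\rho)$. Every such monomial lies in $\fq R_\fp$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm(2.1)}]
Suppose that $s_n\in I^n\tl{I^c}+I^{n+1}$. By (2.2.5), $s_n\in I^n\fa$. Put
\[
\fh:=(z,b_1,\dots,b_N)=(z,B_1,\dots,B_N)\subset\fa.
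\]
Modulo $\fh$, the ideal $I$ is generated by $u^k$. So $u^{kn}(au^\rho-q)\in\fh$ for some $q\in\fa$. The second set of generators of $\fh$ does not involve $u$, so $u$ is not a zero-divisor modulo $\fh$. Therefore $au^\rho\in\fa$. This is false, since no monomial generator of $\fa$ divides $au^\rho$. Together with (2.2.4), this proves the non-inclusion.

Finally, $\ell(I)=\ell$. For otherwise (1.6.2), applied with $\ell-1$ in place of $\ell$, would give $\tl{I^{n+\ell-1}}\subset I^{n+1}$.
\end{proof}

\noindent\emph{Remarks} \textbf{(2.3).}
(a) Let $c_p(\ell)$ be the largest integer $c$ such that $\tl{I^{n+\ell-1}}\subset I^n\tl{I^c}$ for all $n\ge1$ and all $\ell$-generated ideals in regular local rings of characteristic $p$. Conjecture $(*)$ predicts $c_p(\ell)=\ell-1$. Theorems (1.5) and (2.1) give, for $\ell\ge3$,
\[
1\ \le\ c_p(\ell)\ \le\ \ell-1-\frac{p-1}{p(p+1)}\,(\ell-2).
\]
In particular $c_p(3)=1$. For $p=2$ or $3$ the upper bound is $(5\ell-4)/6$.

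(b) We do not know the value of $c_p(\ell)$ for $\ell\ge4$, nor whether it tends to infinity with $\ell$.

\section*{3. Primary ideals}

In this section $(R,\fm)$ is a regular local ring of dimension $d\ge2$, and $I$ is $\fm$-primary. We show that in this case the phenomenon of Theorem (2.1) does not occur.

\begin{claim}{Theorem (3.1)}
For all $n\ge1$,
\[
I^n\,\tl{I^{d-1}}\ \subset\ \tl{I^{n+d-1}}\ \subset\ I^n\,\tl{I^{d-1}}+I^{n+1}.
\]
\end{claim}

The proof rests on the following formula. For $d=2$ it is Proposition (3.3) of \cite{L}, whose Koszul and duality argument we follow. Where vanishing is available the formula should be regarded as known (cf.\ \cite{L4}), and in characteristic $p$ it can also be extracted from the theory of test ideals \cite{HY}. We use vanishing up to finite covers, which holds also in mixed characteristic.

\begin{claim}{Proposition (3.2)}
If $I$ is generated by a system of parameters $f_1,\dots,f_d$, then
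\[
I:\bar I=I+\tl{I^{d-1}}.
\]
\end{claim}

We need the following published result. Let $R$ be complete, let $Y\to\Spec R$ be projective and birational with $Y$ integral, and let $E$ be the closed fiber. If $R/\fm$ has positive characteristic, let $Y^\sharp$ be the normalization of $Y$ in an algebraic closure of its function field. Otherwise let $Y^\sharp$ be a resolution of singularities of $Y$. Then for every globally generated invertible sheaf $\mathcal M$ on $Y$, we have
\begin{equation}
H^i_E(Y^\sharp,\mathcal M^{-1})=0\qquad(i<d).\tag{3.2.1}
\end{equation}
(Here $\mathcal M$ and $E$ are pulled back to $Y^\sharp$. The sheaf $\mathcal M$ is big because the map is birational.) In the first case this is Bhatt's vanishing theorem \cite{B}, in the form given in \cite[\S3, Cor.~3.7]{B+}. In the second it is \cite[Thm.~B]{Mu}, dualized by \cite[p.~188]{L2}.

\begin{proof}[Proof of {\rm(3.2)}]
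Put $A:=\tl{I^{d-1}}$. By (1.5), $\bar IA\subset\tl{I^d}\subset I$, so $I+A\subset I:\bar I$. The ring $R/I$ is artinian and Gorenstein, so $I:(I:A)=I+A$. For the opposite inclusion it therefore suffices to show that $I:A\subset\bar I$.

Since $R/I^{d-1}$ is artinian, finitely many prime divisors centered at $\fm$ suffice to define $A$. The ring of each lies on the normalized blowup of some ideal $J$, hence on that of $J+\fm^t$ for $t\gg0$. Let $Y$ be the normalized blowup of the product of $I$ and these $\fm$-primary ideals, and put $\cL:=I\cO_Y$. Then
\[
A=H^0(Y,\cL^{d-1}\otimes\cD_Y),\qquad U:=Y\setminus E\cong\Spec R\setminus\{\fm\}.
\]
This description of $A$ is preserved by base change to the completion of $R$, and the integral closure of $I$ in the completion contracts to $\bar I$. So we may assume that $R$ is complete.

By duality \cite[p.~188]{L2}, $H^d_E(Y,\cL^{1-d})\cong\Hom_R(A,H^d_\fm(R))$. Under this isomorphism the boundary map
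\[
\partial\colon H^d_\fm(R)=H^{d-1}(U,\cO_U)\to H^d_E(Y,\cL^{1-d})
\]
sends a class $\xi$ to the map $s\mapsto s\xi$. Let $x\in I:A$. Then $A$ annihilates the \v Cech class $\xi:=[x/f_1\cdots f_d]$, so $\partial\xi=0$.

Consider the locally split exact Koszul complex of $f_1,\dots,f_d$ on $Y$,
\[
0\to\cL^{1-d}\to\dots\to(\cL^{1-j})^{\oplus\binom dj}\to\dots\to\cO_Y^{\oplus d}\to\cL\to0.
\]
Its iterated connecting maps are the rows of a diagram which commutes up to sign:
\[
\begin{array}{ccc}
H^0(U,\cL)&\longrightarrow&H^{d-1}(U,\cL^{1-d})\\[2pt]
\big\downarrow{\scriptstyle\partial}&&\big\downarrow{\scriptstyle\partial}\\[4pt]
H^1_E(Y,\cL)&\longrightarrow&H^d_E(Y,\cL^{1-d}).
\end{array}
\]
The top row takes $x$ to $\pm\xi$. So the bottom row takes $\partial x$ to zero. After pullback to $Y^\sharp$ the bottom row is injective, because by (3.2.1),
\[
H^j_E(Y^\sharp,\cL^{1-j})=0\qquad(1\le j\le d-1).
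\]
Thus $\partial x$ vanishes on $Y^\sharp$. That is, $x$ is a global section of $I\cO_{Y^\sharp}$. Every valuation of $K$ that is nonnegative on $R$ has an extension with a center on $Y^\sharp$. So the valuative criterion gives $x\in\bar I$.
\end{proof}

\begin{proof}[Proof of {\rm(3.1)}]
The first inclusion is clear. For the second, (1.6.1) allows us to assume that $R/\fm$ is infinite. We may then replace $I$ by a reduction generated by a system of parameters $f_1,\dots,f_d$.

Let $s\in\tl{I^{n+d-1}}$. By (1.5), we can write $s=\sum_{|\alpha|=n}a_\alpha f^\alpha$. For any $x\in\bar I$ we have, again by (1.5),
\[
xs\in\tl{I^{n+d}}\subset I^{n+1}.
\]
The $f_i$ form a regular sequence, so $xa_\alpha\in I$ for every $\alpha$. Hence $a_\alpha\in I:\bar I=I+\tl{I^{d-1}}$, by (3.2).
\end{proof}

\begin{thebibliography}{MMRS}

\bibitem[AH]{AH} I. M. Aberbach and C. Huneke, \emph{An improved Brian\c con-Skoda theorem with applications to the Cohen-Macaulayness of Rees algebras}, Math. Ann. \textbf{297} (1993), 343--369.

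\bibitem[Aj]{Aj} R. Ajit, \emph{On a Grauert-Riemenschneider vanishing theorem in dimension 3}, arXiv:2511.04906.

\bibitem[B]{B} B. Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[B+]{B+} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023), 69--227.

\bibitem[BE]{BE} D. A. Buchsbaum and D. Eisenbud, \emph{Generic free resolutions and a family of generically perfect ideals}, Adv. Math. \textbf{18} (1975), 245--301.

\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compositio Math. \textbf{151} (2015), 2131--2144.

\bibitem[HS]{HS} R. H\"ubl and I. Swanson, \emph{Adjoints of ideals}, Michigan Math. J. \textbf{57} (2008), 447--462.

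\bibitem[HY]{HY} N. Hara and K. Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3143--3174.

\bibitem[Is]{Is} S. Ishii, \emph{Kawamata-Viehweg and Lipman's vanishings for sequences of blow-ups at regular closed points}, arXiv:2610.26518.

\bibitem[IY]{IY} R. Ishizuka and S. Yoshikawa, \emph{On Lipman's vanishing conjecture}, arXiv:2612.26046.

\bibitem[L]{L} J. Lipman, \emph{Adjoints of ideals in regular local rings}, with an appendix by S. D. Cutkosky, Math. Res. Lett. \textbf{1} (1994), 739--755.

\bibitem[L2]{L2} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. \textbf{107} (1978), 151--207.

\bibitem[L3]{L3} J. Lipman, \emph{Notes on derived functors and Grothendieck duality}, in Lecture Notes in Math. 1960, Springer, 2009.

\bibitem[L4]{L4} J. Lipman, \emph{A vanishing theorem for finitely supported ideals in regular local rings}, arXiv:math/0702082. (On the status of its vanishing theorem, see \cite{IY}.)

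\bibitem[LS]{LS} J. Lipman and A. Sathaye, \emph{Jacobian ideals and a theorem of Brian\c con-Skoda}, Michigan Math. J. \textbf{28} (1981), 199--222.

\bibitem[MMRS]{MMRS} L. Ma, P. M. McDonald, R. R.G. and K. Schwede, \emph{The Brian\c con-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, arXiv:2510.11540.

\bibitem[Mu]{Mu} T. Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, arXiv:2101.10397.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in C. P. Ramanujam: A Tribute, Springer, 1978, 273--278.

\end{thebibliography}

\end{document}
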